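\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\E}{\mathcal{E}}

\begin{document}

\title[Stability of the PMT without Excision]{Green's Functions and the Stability of the Positive Mass Theorem without Excision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove stability of the Positive Mass Theorem (PMT) on the whole exterior region of an asymptotically flat 3-manifold, with no curvature hypothesis beyond nonnegative scalar curvature. At every pair of points, the reciprocal $\rho=1/(4\pi G)$ of the Green's function agrees with the Euclidean distance in harmonic coordinates up to an error $C(m+\sqrt{m\rho})$. Here $m$ is the ADM mass, $C$ is universal, and the rate $\sqrt m$ is optimal. We then show that if the masses tend to zero, a conformal change on sets of vanishing boundary area makes the entire manifolds converge to Euclidean space in both the Gromov-Hausdorff (GH) and the Sormani-Wenger Intrinsic Flat (SWIF) sense.
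\end{abstract}

\maketitle

\section{Introduction}

The Positive Mass Theorem (PMT) of Schoen and Yau \cite{SY} and Witten \cite{W} asserts that a complete, asymptotically flat 3-manifold of nonnegative scalar curvature has nonnegative ADM mass, and that only Euclidean space has mass zero. The stability problem asks in what sense a manifold of small mass is close to Euclidean space. We give two answers, both of which apply to every point outside the horizon.

Thin gravity wells rule out Gromov-Hausdorff (GH) convergence. Lee and Sormani \cite{LS} conjectured Sormani-Wenger Intrinsic Flat (SWIF) convergence instead and proved it in rotational symmetry. Allen \cite{A} obtained uniform, GH and SWIF convergence for regions foliated by a smooth Inverse Mean Curvature Flow (IMCF), under curvature bounds along the flow. Kazaras, Khuri and Lee \cite{KKL} obtained GH convergence under hypotheses which include a lower Ricci bound. Some such hypothesis is needed, because the drawstrings of Kazaras and Xu \cite{KX} create shortcuts at arbitrarily small mass and give a counterexample to the conjecture.

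The strongest general result is due to Dong and Song \cite{DS}, and was extended to all dimensions by Wang and Zhang \cite{WZ}. Confirming a conjecture of Huisken and Ilmanen \cite{HI}, it gives GH convergence after a set of small boundary area has been cut out. It says nothing about the points of that set, whose volume and diameter may be large. The recent survey of Sormani \cite{S} lists the choice of a notion of convergence as an open question, even in dimension three.

We work in the following class.

\begin{Def}\label{class}
Let $\mathcal M$ be the class of smooth, complete Riemannian manifolds $(M^3,g)$ such that:
\begin{enumerate}
\item $M$ is diffeomorphic to $\R^3$ minus finitely many open balls with disjoint closures, and $\partial M$ is minimal or empty;
\item $g_{ij}=\delta_{ij}+O_3(|x|^{-\tau})$ at infinity for some $\tau\in(\frac12,1)$;
\item the scalar curvature $R$ is nonnegative and integrable.
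\end{enumerate}
\end{Def}

The region outside the outermost minimal surface always satisfies (1) \cite[Lemma 4.1]{HI}, so this is the setting of the conjecture of Lee and Sormani. We also allow interior minimal surfaces.

Throughout, \emph{harmonic} includes the Neumann condition on $\partial M$. We write $m$ for the ADM mass and $\Phi:M\to\R^3$ for a harmonic map asymptotic to the coordinates $x$. Let $G$ be the Neumann Green's function of $-\Delta$ which vanishes at infinity, and define
\begin{align*}
\rho(p,q)=\rho_p(q)=\frac1{4\pi G(p,q)},\qquad \rho(p,p)=0.
\end{align*}
In Euclidean space $\rho$ is the distance function.

\begin{thm}\label{Green}
There is a universal constant $C$ such that for every $(M,g)\in\mathcal M$ and all $p,q\in M$,
\begin{align}\label{mainEst}
\Big|\rho(p,q)-|\Phi(p)-\Phi(q)|\Big|\le C\left(m+\sqrt{m\,\rho(p,q)}\right).
\end{align}
Every point of $\R^3$ lies within distance $Cm$ of $\Phi(M)$.
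\end{thm}

\begin{rmrk}
The points $p,q$ may lie at the bottom of a well, on a drawstring or on the horizon. The constant depends neither on a Sobolev constant nor on the asymptotics of $g$. Example \ref{exSharp} shows that the rate $\sqrt m$ is optimal, and Example \ref{exMisner} shows that hypothesis (1) cannot be dropped.
\end{rmrk}

The function $\rho$ need not satisfy the triangle inequality, but for each scale $L>0$ it determines the metric
\begin{align*}
d_L(p,q)=\sup_{z\in M}\big|\min\{\rho(p,z),L\}-\min\{\rho(q,z),L\}\big|.
\end{align*}
In Euclidean space this is $d^0_L(y,y')=\min\{|y-y'|,L\}$.

\begin{Cor}\label{GHCor}
If $(M,g)\in\mathcal M$ and $L\ge m$ then
\begin{align*}
d_{GH}\big((M,d_L),(\R^3,d_L^0)\big)\le C\sqrt{mL}.
\end{align*}
\end{Cor}

\begin{rmrk}
Lee, Naber and Neumayer \cite{LNN} proposed replacing the Riemannian distance by an analytic one in problems of this kind. Their results on the $d_p$ distance assume almost Euclidean entropy, which small mass does not provide.
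\end{rmrk}

Our second theorem concerns Riemannian distances. It says that the exceptional set of Huisken and Ilmanen need not be removed. Rescaling the metric on it conformally is enough.

\begin{thm}\label{Conformal}
Let $(M_j,g_j)\in\mathcal M$ have masses $m_j\to0$. There are compact sets $Z_j\subset M_j$ with $|\partial Z_j|_{g_j}\to0$, and smooth functions $\lambda_j>0$ equal to $1$ outside $Z_j$, with the following property. If $\hat g_j=\lambda_j^2g_j$, then for every choice of $p_j\in M_j$,
\begin{align*}
(M_j,\hat g_j,p_j)\longrightarrow(\R^3,0)\quad\text{in the pointed GH sense.}
\end{align*}
Moreover, for almost every $r>0$ the balls $B_{\hat g_j}(p_j,r)$ converge in the SWIF sense to the Euclidean ball of radius $r$, and their volumes converge to $\frac43\pi r^3$.
\end{thm}

\begin{rmrk}
Thus the conformal class is stable even though the metric is not. We do not claim that $\hat g_j$ has nonnegative scalar curvature. Theorem \ref{Conformal} needs more than the area bound of \cite{DS}, since a set with small boundary area can be long, and shrinking it would then create a shortcut. Theorem \ref{Loewner} provides the missing control.
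\end{rmrk}

\begin{rmrk}
We build on the mass inequality of Bray, Kazaras, Khuri and Stern \cite{BKKS}, the chart of Dong and Song \cite{DS}, and the monotonicity formula of Agostiniani, Mazzieri and Oronzio \cite{AMO} (see also Colding \cite{Co} and Munteanu and Wang \cite{MW}). These give estimates on average. To reach every point we apply the monotonicity formula to a \emph{sum of two} Green's functions. If $\rho(p,q)$ is small then the level sets of the sum become connected early, and this forces $p$ and $q$ to have nearly the same position in $\R^3$.
\end{rmrk}

In Section \ref{secBack} we collect the results which we quote.

In Section \ref{secEst} we show that Green's functions, and more general potentials, are radial on average in harmonic coordinates.

In Section \ref{secUnif} we turn this into pointwise estimates and bound the diameter of a connected set by its capacities.

In Section \ref{secStab} we construct the conformal factors and prove the main theorems. Section \ref{secEx} contains three examples.

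\section{Background on Convergence and Harmonic Functions}\label{secBack}

The letter $C$ denotes universal constants, and subscripts such as $C_\delta$ indicate dependence on parameters. Balls $B_r(z)$ are Euclidean, and $|\cdot|$ applied to a set is its volume or area. We assume $m>0$, since otherwise $M$ is Euclidean space.

\subsection{GH and SWIF Convergence}

A map which distorts distances by at most $\epsilon$ and has $\epsilon$-dense image bounds the GH distance by $2\epsilon$. The SWIF distance $d_{\mathcal F}$ of \cite{SW} is the infimum of the flat distances between the images of two integral current spaces under distance preserving maps into a common complete metric space. Subsets carry the restricted distance. We use the following estimate, which is of the type introduced by Lakzian and Sormani \cite{LaS}.

\begin{lem}\label{flat}
Let $U$ be a precompact set of finite perimeter in an oriented Riemannian 3-manifold, and let $O$ be an open set of finite perimeter in a ball $B\subset\R^3$. Let $\sigma:\overline O\to U$ be a smooth orientation preserving embedding with $\|d\sigma\|\le2$ which distorts distances by at most $\epsilon$. Then
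\begin{align*}
d_{\mathcal F}(U,B)\le\Vol(U\setminus\sigma(O))+|B\setminus O|+C\epsilon(|O|+|\partial O|).
\end{align*}
\end{lem}

\begin{proof}
Extend the two metrics to $U\sqcup B$ by $d(x,y)=\epsilon+\inf_{z\in O}\big(d(x,\sigma(z))+|z-y|\big)$, and embed this space in $\ell^\infty$. The straight line homotopy $O\times[0,\epsilon]\to\ell^\infty$ from $y$ to $\sigma(y)$ is locally $3$-Lipschitz. Its boundary consists of $O$, $\sigma(O)$ and the image of $\partial O\times[0,\epsilon]$. This gives the last term, and the other two are the masses of the remaining pieces.
\end{proof}

\subsection{Harmonic Functions and the Mass}

We recall that $\Phi=x+O_2(|x|^{1-\tau})$. Hence $\Phi$ is proper, and is a diffeomorphism over the complement of a large ball. Quotients such as the one below are taken to be zero where the denominator vanishes.

\begin{thm}[Bray, Kazaras, Khuri and Stern \cite{BKKS}]\label{BKKS}
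For $(M,g)\in\mathcal M$ each component of $\Phi$ satisfies
\begin{align*}
\int_M\frac{|\nabla^2\Phi^i|^2}{|\nabla\Phi^i|}\le16\pi m.
\end{align*}
\end{thm}

This is stated in \cite{BKKS} for exterior regions, and the properties used there are those of Definition \ref{class}.

Suppose that $1/b$ is harmonic near infinity and $b/|x|\to1$. Then $b=|x|+O_2(|x|^{1-\tau})$. Put $w=|\nabla b|$, let $H$ be the mean curvature of $\Sigma_t=\{b=t\}$ with respect to $\nu=\nabla b/w$, and define, following \cite{AMO},
\begin{align}\label{Fdef}
F(t)=4\pi t+\int_{\Sigma_t}\Big(\frac{w^2}t-Hw\Big)\ \ge\ -\frac t4\int_{\Sigma_t}H^2.
\end{align}

\begin{thm}[Miao {\cite[Theorem 2.1]{M2}}]\label{Miao}
$F(t)\to8\pi m$ as $t\to\infty$.
\end{thm}

To obtain this form, apply the cited theorem to $1-t_0/b$ outside a large level set $\Sigma_{t_0}$ and subtract its two limits.

\section{Estimates Using Harmonic Coordinates}\label{secEst}

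\subsection{The Chart of Dong and Song}

Let $\gamma^{ij}=g(\nabla\Phi^i,\nabla\Phi^j)$ and let $Q=|\gamma-I|$ be the Hilbert-Schmidt norm. For $0<s\le\frac12$ let $\Omega_s$ be the unbounded component of $\{Q<s\}$. On $\partial M$ the matrix $\gamma$ is singular, so $Q\ge1$ there. By Theorem \ref{BKKS},
\begin{align}\label{Qenergy}
\int_{\Omega_{1/2}}|\nabla Q|^2+|\nabla^2\Phi|^2\le Cm.
\end{align}
The next result is essentially contained in \cite[Section 3]{DS}. We prove it in the form which we need.

\begin{prop}\label{chart}
For $0<\delta\le\frac12$ there are a smooth open set $Y\subset\R^3$ with bounded complement and an embedding $\sigma:\overline Y\to\Omega_\delta$ such that $\Phi\circ\sigma=\mathrm{id}$ and
\begin{align*}
|\partial Y|\le C_\delta m^2,\qquad|\R^3\setminus Y|+\Vol(\Omega_{\delta/4}\setminus\sigma(Y))\le C_\delta m^3.
\end{align*}
\end{prop}

\begin{proof}
For a regular value $s$ of $Q$, let $N_s(y)$ be the number of preimages of $y$ in $\Omega_s$. The Jacobian of $\Phi$ has one sign on $\Omega_s$, so $N_s$ has total variation at most $C|\partial\Omega_s|$. Since $N_s-1$ is integer valued with compact support, the Sobolev inequality gives
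\begin{align}\label{mult}
\int_{\R^3}|N_s-1|\le C|\partial\Omega_s|^{3/2}.
\end{align}
For $s<s'$ the area formula, the coarea formula and \eqref{Qenergy} now give
\begin{align}
\Vol(\Omega_{s'}\setminus\Omega_s)&\le C\big(|\partial\Omega_s|^{3/2}+|\partial\Omega_{s'}|^{3/2}\big),\label{vol1}\\
\int_s^{s'}|\partial\Omega_t|\,dt&\le C\sqrt{m\Vol(\Omega_{s'}\setminus\Omega_s)}.\label{vol2}
\end{align}
For $0<h<\delta/4$ put $V(h)=\Vol(\Omega_{\delta/2+h}\setminus\Omega_{\delta/2-h})$ and $h'=\frac12(h+\delta/4)$. Use \eqref{vol2} to choose a level in each of the two intervals between $\delta/2\pm h$ and $\delta/2\pm h'$. Then \eqref{vol1} gives
\[V(h)\le C(mV(h'))^{3/4}(h'-h)^{-3/2}.\]
The finite number $\Theta=\sup_h(\delta/4-h)^6V(h)$ therefore satisfies $\Theta\le C(m\Theta)^{3/4}$, so $\Theta\le Cm^3$. By \eqref{vol2} there is a regular value $s\in(\delta/4,3\delta/4)$ with $|\partial\Omega_s|\le C_\delta m^2$.

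Remove from $\R^3$ a thin, smooth, closed neighborhood of the immersed surface $\Phi(\partial\Omega_s)$, with boundary area at most $C|\partial\Omega_s|$. Let $Y$ be the unbounded component of the rest. Over $\overline Y$ the map $\Phi|_{\Omega_s}$ is a proper local diffeomorphism which has one sheet near infinity. Hence it has an inverse $\sigma$. The volume bounds follow from the isoperimetric inequality and \eqref{mult}.
\end{proof}

Call a pair $(y,y')$ \emph{good} if the segment $[y,y']$ lies in $Y$, and \emph{bad} otherwise. Projecting $\partial Y$ along a vector $v$ shows that
\begin{align}\label{bad}
|\{y:(y,y+v)\text{ is bad}\}|\le|\R^3\setminus Y|+|v|\,|\partial Y|.
\end{align}
Until Section \ref{secStab} we fix $\delta=\frac12$ and identify $Y$ with $\sigma(Y)$. On $Y$ the metric $g$ is uniformly equivalent to the Euclidean metric.

\begin{lem}\label{segments}
Let $B$ be any ball of radius $r$.
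\begin{enumerate}
\item If $r\ge m$, the proportion of bad pairs in $B\times B$ is at most $Cm^2/r^2$.
\item If $f\ge0$ then $\fint_{B\times B}\int_{[y,y']}f\le Cr\fint_Bf$.
\item Let $f:\R^3\to[0,1]$ be locally Lipschitz on $Y$ and tend to $0$ at infinity. If $\mu\ge m$ and $\int_Y|\nabla f|^2\le\mu$, then $\fint_Bf\le C\sqrt{\mu/r}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{bad}. Part (2) is the Euclidean case of the segment inequality of Cheeger and Colding \cite{CC}. In (3) we may assume $r\ge\mu$. By (1) and (2),
\begin{align*}
\fint_{B\times B}|f(y)-f(y')|\le\frac C{r^2}\int_{B\cap Y}|\nabla f|+\frac{Cm^2}{r^2}\le C\sqrt{\mu/r}.
\end{align*}
So the averages of $f$ over concentric balls of radii $2^kr$ and $2^{k+1}r$ differ by at most $C\sqrt{\mu/(2^kr)}$. These averages tend to zero, and we sum over $k\geq 0$.
\end{proof}

\subsection{Level Set Estimates}

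The following is Stern's inequality \cite{St}, with the boundary treated as in \cite{BKKS}, for functions which need not be harmonic. We write $w,\nu,\Sigma_t,H$ for the objects attached to the function in question, and $n(t)$ for the number of components of $\Sigma_t$.

\begin{lem}\label{Stern}
Let $v$ be smooth on the compact set $\{s\le v\le t\}$, where $s,t$ are regular values. Assume that $v$ satisfies the Neumann condition and that $\Delta v=T(\nabla v,\nabla v)$ for a smooth tensor $T$. Then $J(a)=\int_{\Sigma_a}Hw$ satisfies
\begin{align*}
J(t)-J(s)+\int_{\{s<v<t\}}\frac{|\nabla^2v|^2-(\Delta v)^2}{2w}\le4\pi\int_s^tn(a)\,da.
\end{align*}
\end{lem}

\begin{proof}
Let $X=\nabla w-(\Delta v)\nu$, so that $g(X,\nu)=-Hw$. Where $w>0$, the Bochner formula and the Gauss equation give
\begin{align*}
\dv X=\frac{|\nabla^2v|^2-(\Delta v)^2}{2w}+\frac w2(R-2K_\Sigma),
\end{align*}
with $K_\Sigma$ the Gauss curvature of the level set. The level sets meet $\partial M$ orthogonally and $\partial M$ is minimal. Hence the outward flux density of $X$ on $\partial M$ is $wk_g$, where $k_g$ is the geodesic curvature of $\partial\Sigma_a$. If there are no critical points, the claim follows from the divergence theorem, the coarea formula and
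\[\int_{\Sigma_a}K_\Sigma+\int_{\partial\Sigma_a}k_g=2\pi\chi(\Sigma_a)\le4\pi n(a).\]

In general replace $\nabla w$ by $\nabla\sqrt{w^2+\epsilon}$ in $X$. By the Bochner formula and the form of $\Delta v$, the new field has divergence at least $-C'w$ and flux density at most $C'w$ on $\partial M$, with $C'$ independent of $\epsilon$. So if $I$ is an open set containing the critical values, $v^{-1}(I)$ contributes an error of at most $C'\int_I(|\Sigma_a|+|\partial\Sigma_a|)\,da$. Off $v^{-1}(I)$ the fields converge smoothly as $\epsilon\to0$. By Sard's theorem we may then let $|I|\to0$.
\end{proof}

Since $M$ is simply connected, each component of a compact regular level set separates $M$. Therefore
\begin{align}\label{count}
n(t)=\#\{\text{components of }M\setminus\Sigma_t\}-1.
\end{align}

Now suppose that $1/b$ is harmonic on $\{b\ge s\}$ and $b/|x|\to1$. Then $\Delta b=2w^2/b$, and for regular $t\ge s$,
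\begin{align}\label{flux}
\int_{\Sigma_t}w=4\pi t^2.
\end{align}
Define the trace free tensor
\begin{align*}
P=\nabla^2b-b^{-1}(w^2g-db\otimes db),
\end{align*}
which vanishes for a Euclidean distance function. We have $dw=P(\nu,\cdot)$, and expanding $|\nabla^2b|^2$ gives
\begin{align*}
\frac{|\nabla^2b|^2-(\Delta b)^2}{2w}=\frac{|P|^2}{2w}-\frac wb\,\partial_\nu w-\frac{w^3}{b^2}=\frac{|P|^2}{2w}-\dv\Big(\frac wb\nabla b\Big).
\end{align*}
For regular $s$, Lemma \ref{Stern} and Theorem \ref{Miao} thus give the inequality of \cite{AMO} in the form
\begin{align}\label{AMO}
\frac12\int_{\{b>s\}}\frac{|P|^2}w\le8\pi m-F(s)+4\pi\int_s^\infty(n(t)-1)\,dt.
\end{align}

\begin{lem}\label{twoPole}
Let $p,q$ be interior points, possibly equal, and let $b=b_{pq}=2/(\rho_p^{-1}+\rho_q^{-1})$. Then
\begin{align*}
\int_M\frac{|P|^2}w\le16\pi\big(m+\rho(p,q)\big).
\end{align*}
\end{lem}

\begin{proof}
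By the maximum principle and the Hopf lemma, $\{b>t\}$ is connected and each component of $\{b<t\}$ contains $p$ or $q$. So $n(t)\le2$ by \eqref{count}. If $t>2\rho(p,q)$, the connected set $\{\rho_p<t/2\}$ contains both poles. It lies in $\{b<t\}$ because $b\le2\rho_p$. Hence $n(t)=1$ for these $t$.

Near a pole, $w$ is bounded above and below and $|\nabla^2b|=O(1/b)$. Thus $F(s)\to0$ as $s\to0$, and we apply \eqref{AMO}.
\end{proof}

\subsection{Potentials are Radial on Average}

\begin{Def}
Let $\mu\ge m$. A continuous $b:M\to[0,\infty)$ is a \emph{$\mu$-potential} if $1/b$ is harmonic on $\{b>\mu\}$, $b/|x|\to1$ at infinity, and $\int_{\{b>\mu\}}|P|^2/w\le16\pi\mu$. For such $b$ we put
\begin{align*}
\beta=\min\{1,\ Q+2|w-1|+2\mu/b\}\ \text{ on }Y\cap\{b>\mu\},
\end{align*}
and $\beta=1$ on the rest of $\R^3$.
\end{Def}

Where $\beta<1$ we have $b>2\mu$ and $\frac12<w<\frac32$. Also $\int_{\{b>\mu\}}|\nabla b^{-1}|^2=4\pi/\mu$ by \eqref{flux}. With \eqref{Qenergy} this gives $\int_Y|\nabla\beta|^2\le C\mu$. So by Lemma \ref{segments},
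\begin{align}\label{beta}
\fint_B\beta\le C\sqrt{\mu/r}\quad\text{for every ball $B$ of radius $r$.}
\end{align}
Below, an expression $\min\{1,\beta+\cdots\}$ is understood to equal $1$ where $\beta=1$.

\begin{prop}\label{radial}
Every $\mu$-potential $b$ has a \emph{center} $c\in\R^3$ such that for all $r>0$,
\begin{align*}
\fint_{B_r(c)}\E_r\le C\sqrt{\mu/r},\qquad\text{where }\ \E_r(y)=\min\Big\{1,\ \beta+\frac{\big|b(y)-|y-c|\big|}r\Big\}.
\end{align*}
\end{prop}

\begin{proof}
Consider $\Xi=\Phi-b\,d\Phi(\nabla b)$. For a Euclidean distance function this map is constant and equal to the pole. In general,
\begin{align}\label{dXi}
d\Xi^i=(1-w^2)\,d\Phi^i-b\,\nabla^2\Phi^i(\nabla b,\cdot)-b\,P(\nabla\Phi^i,\cdot).
\end{align}
Since $|y-\Xi|=b\,|d\Phi(\nabla b)|$, on $\{\beta<1\}$ we have
\begin{align}\label{bXi}
b\le4|y-\Xi|,\qquad\big|b-|y-\Xi|\big|\le Cb\beta.
\end{align}
Put $e_{z,r}=\min\{1,\beta+|\Xi-z|/r\}$. By \eqref{bXi}, $\E_r\le Ce_{c,r}$ on $B_r(c)$, so it suffices to estimate $e_{c,r}$.

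\emph{Step 1.} We claim that if $r\ge\mu$ and $\fint_{B_r(z)}e_{z,r}\le\frac14$, then there is $z'$ with
\begin{align}\label{step}
|z'-z|\le r/2,\qquad\fint_{B_r(z')}e_{z',r}\le C_1\sqrt{\mu/r},
\end{align}
where $C_1$ is universal. Let $B=B_{2r}(z)$ and
\[\mathcal D=\big(|\nabla\beta|+|P|+|\nabla^2\Phi|+\beta/r\big)\mathbf 1_{\{\beta<1\}}.\]
The Cauchy-Schwarz inequality and \eqref{beta} give $r\fint_B\mathcal D\le C\sqrt{\mu/r}$. On $B\cap\{e_{z,r}<1\}$ we have $b\le12r$, so \eqref{dXi} gives $|\nabla\beta|+|\nabla\Xi|/r\le C\mathcal D$ there.

Let $(y,y')\in B\times B$ be good, with $e_{z,r}(y)\le\frac12$. If $\int_{[y,y']}\mathcal D$ is less than a small universal constant, then by continuity $e_{z,r}<1$ on the whole segment, and we can integrate the bound on $\nabla\Xi$. So in every case
\begin{align*}
\min\{1,|\Xi(y')-\Xi(y)|/r\}\le C\int_{[y,y']}\mathcal D.
\end{align*}
The points with $e_{z,r}\le\frac12$ fill at least $\frac1{16}$ of $B$. By Lemma \ref{segments} we can choose such a $y$ for which the left side, taken to be $1$ for bad pairs, has average at most $C\sqrt{\mu/r}$ over $y'\in B$. Together with \eqref{beta} this proves \eqref{step} for $z'=\Xi(y)$.

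\emph{Step 2.} Let $r_k=2^kK\mu$ for $k\ge0$, with $K$ a large universal constant. By the asymptotics of $b$ and $\Phi$ we have $\beta\to0$ and $\Xi=o(|y|)$. So Step 1 applies to $(z,r)=(0,r_k)$ for all $k\ge k_0$, where $k_0$ may depend on $M$ and $b$. Call the resulting points $z_k$. For $k<k_0$ define $z_k$ by downward induction, applying Step 1 to $(z_{k+1},r_k)$. This is allowed because
\[\fint_{B_{r_k}(z_{k+1})}e_{z_{k+1},r_k}\le16\fint_{B_{r_{k+1}}(z_{k+1})}e_{z_{k+1},r_{k+1}}\le16C_1K^{-1/2}\le\tfrac14.\]

For every $k$ we have $|z_k-z_{k+1}|\le\frac32r_k$, so $B_{r_k/2}(z_k)\subset B_{r_{k+1}}(z_{k+1})$. At some point of the smaller ball, $e_{z_k,r_k}+e_{z_{k+1},r_{k+1}}\le72C_1\sqrt{\mu/r_k}<1$. It follows that $|z_k-z_{k+1}|\le C\sqrt{\mu r_k}$, with $C$ independent of $K$. Thus $c=z_0$ satisfies $|c-z_k|\le C\sqrt{\mu r_k}\le r_k/2$.

Given $r\ge K\mu$, choose $r_k\in[2r,4r)$. Then $B_r(c)\subset B_{r_k}(z_k)$ and $e_{c,r}\le4e_{z_k,r_k}+|c-z_k|/r$, which gives the estimate. For $r<K\mu$ the estimate is trivial.
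\end{proof}

By Lemma \ref{twoPole}, $\rho_p$ is an $m$-potential for each interior point $p$. We fix a center $c(p)$ for it and write $\E^p_r$ for the corresponding error.

\begin{Cor}\label{compare}
Let $b$ be a $\mu$-potential with center $c$. If $b\le A(\rho_p+\mu)$ for some $A\ge1$, then $|c-c(p)|\le C_A\mu$.
\end{Cor}

\begin{proof}
Let $D=|c-c(p)|$ and $r=D/(10A)$. We may assume that $r/\mu\geq 1$ is so large that $\E_r^p<1$ on half of $B_r(c(p))$. On this set $\rho_p\le2r$, so $b\le3D/10$, while $|y-c|\ge9D/10$. Hence $\E_{2D}\ge\frac3{10}$ there. Proposition \ref{radial} on $B_{2D}(c)$ gives $A^{-3}\le C\sqrt{\mu/D}$.
\end{proof}

\section{Uniform Estimates for the Green's Function}\label{secUnif}

\subsection{Consequences of the Two Pole Estimate}

In this subsection all points are interior points.

\begin{prop}\label{coarse}
There is a universal $C_2\ge1$ such that
\[|c(p)-c(q)|\le C_2\big(m+\rho(p,q)\big).\]
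\end{prop}

\begin{proof}
By Lemma \ref{twoPole}, $b_{pq}$ is a $\mu$-potential with $\mu=m+\rho(p,q)$. It is bounded by both $2\rho_p$ and $2\rho_q$. By Corollary \ref{compare} its center lies within $C\mu$ of both $c(p)$ and $c(q)$.
\end{proof}

We sharpen this with the mean value property. Fix a smooth $\phi\ge0$ supported in $(\frac12,1)$ with $\int\phi(t)t^2dt=1$. Define probability measures on $M$ and on $\R^3$ by
\begin{align*}
\omega_{q,s}=\frac{\phi(\rho_q/s)}{4\pi s^3}|\nabla\rho_q|^2\,dV,\qquad\omega^0_{q,s}=\frac{\phi(|y-c(q)|/s)}{4\pi s^3}\,dy.
\end{align*}
Green's identity on the sets $\{\rho_q<t\}$ shows that
\begin{align}\label{mean}
\int h\,d\omega_{q,s}=h(q)\ \text{ if $h$ is harmonic on }\{\rho_q\le s\},\qquad\int\frac{d\omega_{q,s}}{\rho_p}\le\frac1{\rho(p,q)}.
\end{align}
On $Y$ we have $dV=(\det\gamma)^{-1/2}dy$. So on $B_s(c(q))$ the density of $\omega_{q,s}|_Y$ is at least the density of $\omega^0_{q,s}$ minus $Cs^{-3}\E_s^q$. Let $\kappa$ be the measure on $Y$ whose density is the smaller of the two. By Proposition \ref{radial},
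\begin{align}\label{kappa}
\kappa\le\omega_{q,s},\qquad\kappa\le\omega_{q,s}^0\le Cs^{-3}dy,\qquad\kappa(Y)\ge1-C\sqrt{m/s}.
\end{align}

\begin{prop}\label{sharp}
$\big|\rho(p,q)-|c(p)-c(q)|\big|\le C\big(m+\sqrt{m\rho(p,q)}\big)$.
\end{prop}

\begin{proof}
Let $D=|c(p)-c(q)|$ and let $K$ be a large universal constant.

Suppose first that $D\ge Km$, and put $s=D/(8C_2)\ge m$. If $\rho_q(x)\le s$, then Proposition \ref{coarse} gives $|c(x)-c(q)|\le D/4$. So $|c(x)-c(p)|\ge3D/4$, and the same proposition gives $\rho_p(x)\ge D/(2C_2)$. Thus $h=1/\rho_p$ is harmonic and at most $C/D$ on the whole set $\{\rho_q\le s\}$.

The function $h_0=|y-c(p)|^{-1}$ is Euclidean harmonic and at most $2/D$ on $B_s(c(q))$, which lies in $B_{2D}(c(p))$. We have $|h-h_0|\le C\E^p_{2D}/D$ almost everywhere with respect to $\kappa$. By \eqref{mean} and \eqref{kappa},
\begin{align*}
\Big|\frac1{\rho(p,q)}-\frac1D\Big|&=\Big|\int h\,d\omega_{q,s}-\int h_0\,d\omega^0_{q,s}\Big|\\
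&\le\int|h-h_0|\,d\kappa+\frac CD\sqrt{\frac mD}\le\frac CD\sqrt{\frac mD}.
\end{align*}
For large $K$ this gives $|\rho(p,q)-D|\le C\sqrt{m\rho(p,q)}$.

Suppose now that $D\le Km$. Let $s=K'm$, with $K'\ge K$ universal and large. By \eqref{kappa} and Proposition \ref{radial}, the set $B_{2s}(c(p))\cap\{\E_{2s}^p<1\}$ has $\kappa$-measure at least $\frac12$. On it $\rho_p\le4s$. The inequality in \eqref{mean} gives $\rho(p,q)\le8s$, so $|\rho(p,q)-D|\le Cm$.
\end{proof}

\begin{prop}\label{center}
$|\Phi(q)-c(q)|\le Cm$.
\end{prop}

\begin{proof}
Let $a(q)=|\Phi(q)-c(q)|$ and choose $s=Km$ so that $\kappa(Y)\ge\frac12$. By \eqref{mean},
\[\Phi(q)-c(q)=\int(\Phi-c(q))\,d\omega_{q,s}.\]
On the support of $\kappa$ the integrand has norm at most $s$. At any $x$ with $\rho_q(x)\le s$ it has norm at most $a(x)+Cm$, by Proposition \ref{coarse}. Hence
\begin{align*}
a(q)\le Cm+\tfrac12\sup\{a(x):\rho(q,x)\le s\}.
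\end{align*}
Iterate this $k$ times. The points $x$ which occur satisfy $|c(x)-c(q)|\le Ckm$, and so $\rho_q(x)\le Ckm$ by Proposition \ref{sharp}. The asymptotics give $|\Phi|\le C_{M,q}(1+\rho_q)$, so $a(x)\le C_{M,q}k$ at these points. Therefore $a(q)\le2Cm+2^{-k}C_{M,q}k$, and we let $k\to\infty$.
\end{proof}

\subsection{Diameter and Capacity}

Integrating $\dv(\nabla\rho_p/\rho_p)=|\nabla\rho_p|^2/\rho_p^2$ against $f^2$ gives Hardy's inequality
\begin{align}\label{Hardy}
\int_Mf^2\frac{|\nabla\rho_p|^2}{\rho_p^2}\le4\int_M|\nabla f|^2
\end{align}
for compactly supported Lipschitz $f$, which need not vanish on $\partial M$. The function $f=(|\nabla\rho_p|^{1/2}-2)_+$ has energy at most $Cm$ by Lemma \ref{twoPole}. So \eqref{flux} and \eqref{Hardy} give
\begin{align}\label{cube}
\int_{\{\rho_p<t\}}|\nabla\rho_p|^2+|\nabla\rho_p|^3\le Ct^3\qquad\text{for }t\ge m.
\end{align}

\begin{thm}\label{Loewner}
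Let $(M,g)\in\mathcal M$, and let $f$ be a compactly supported Lipschitz function with $f\ge1$ on a connected set $\Gamma$. Then for all $p,q\in\Gamma$,
\begin{align*}
\rho(p,q)\le C\Big(1+\int_M|\nabla f|^3\Big)\Big(m+\int_M|\nabla f|^2\Big).
\end{align*}
\end{thm}

We will enclose $\Gamma$ by a connected surface with bounded $\int H^2$ and study its equilibrium potential. The surface is a level set of a regularized 3-harmonic function. For the use of $p$-harmonic level sets in mass inequalities see \cite{AMMO}.

\begin{proof}
Call the two factors $\Lambda$ and $\ell$. By continuity, after doubling $f$, we may assume that $p,q$ are interior points.

We may also assume that the double of $(M,g)$ is smooth. Indeed, since $\partial M$ is minimal, symmetric mollification and conformal correction of the double (\cite[Section 6]{B}, \cite{M1}) give metrics in $\mathcal M$ with this property which converge uniformly to $g$ and whose masses converge to $m$. The Green's functions and the two integrals converge under uniform convergence of metrics. Regularity along $\partial M$ below then follows by reflection.

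\emph{Step 1.} Replace $f$ by $\max\{f,(2-\rho_p/\ell)_+,(2-\rho_q/\ell)_+\}$, and add the sets $\{\rho_p<\ell\}$ and $\{\rho_q<\ell\}$ to $\Gamma$. The new $\Gamma$ is connected. By \eqref{cube}, after smoothing we have $f\ge\frac9{10}$ on $\Gamma$, $f\geq0$ everywhere, and
\[\int|\nabla f|^3\le C\Lambda,\qquad\int|\nabla f|^2\le C\ell.\]
Choose regular values $a_0$ near $\frac34$ and $a_1$ near $\frac14$ of both $f$ and $f|_{\partial M}$. Let $A_i$ be the component of $\{f\ge a_i\}$ containing $\Gamma$, together with the bounded components of its complement. Then $A_0$ lies in the interior of $A_1$, and both sets are connected with connected complement.

For small $\eta>0$ let $v$ minimize $\int_{A_1\setminus A_0}(|\nabla v|^2+\eta)^{3/2}$ among functions equal to $0$ on $A_0$ and to $1$ outside $A_1$. By standard regularity $v$ is continuous, and it is smooth on $\{0<v<1\}$. Comparison with $(a_0-f)/(a_0-a_1)$ gives $\int|\nabla v|^3\le C\Lambda$. For $0<t<1$ the sets $\{v<t\}$ and $\{v>t\}$ are connected, since truncating $v$ on an extra component would lower the energy. Thus $n(t)=1$.

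With $w=|\nabla v|$ the equation is $\Delta v=-\nabla^2v(\nabla v,\nabla v)/(w^2+\eta)$. So $|\Delta v|\le|\nabla^2v(\nu,\nu)|$, and hence
\[|\nabla^2v|^2-(\Delta v)^2\ge\tfrac12w^2H^2.\]
Let $\mathcal W(t)=\int_{\Sigma_t}H^2$. Lemma \ref{Stern} gives $J'+\frac14\mathcal W\le4\pi$ in the sense of distributions. Test this with $\zeta^2$ for a fixed nonzero $\zeta\in C_c^\infty(0,1)$, and use $J^2\le\mathcal W\int_{\Sigma_t}w^2$. We find
\begin{align*}
\frac18\int_0^1\zeta^2\mathcal W\,dt\le4\pi\int_0^1\zeta^2dt+8\int_M\zeta'(v)^2w^3\le C\Lambda.
\end{align*}
Fix a regular value $t$ with $\mathcal W(t)\le C\Lambda$, and let $A=\{v\le t\}$. Then $\Gamma\subset A\subset A_1$.

\emph{Step 2.} Let $u$ equal $1$ on $A$, be harmonic outside $A$, and tend to $0$ at infinity. Define $s$ by $4\pi s=\int|\nabla u|^2$. The test function equal to $1$ on $A_1$ and to $\min\{1,f/a_1\}$ elsewhere shows that $s\le C\ell$.

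Put $b=s/u$, so that $b/|x|\to1$. Its regular level sets are connected by the maximum principle and \eqref{count}. By the Hopf lemma they converge smoothly to $\partial A$ as the level decreases to $s$. So \eqref{AMO} and \eqref{Fdef} give
\begin{align*}
\frac12\int_{\{b>s\}}\frac{|P|^2}{|\nabla b|}\le8\pi m+\frac s4\mathcal W(t)\le C\Lambda\ell.
\end{align*}
Hence $b$ is a $\mu$-potential with $\mu=C\Lambda\ell$.

Since $A$ contains $\{\rho_p<\ell\}$, the maximum principle gives $u\ge\ell/\rho_p$ outside $A$. So $b\le C(\rho_p+\mu)$ on $M$, and the same holds for $q$. Corollary \ref{compare} gives $|c(p)-c(q)|\le C\mu$, and Proposition \ref{sharp} gives $\rho(p,q)\le C\mu$.
\end{proof}

\section{Stability of the PMT}\label{secStab}

\subsection{Stability of the Green's Function}

\begin{proof}[Proof of Theorem \ref{Green}]
Propositions \ref{sharp} and \ref{center} give \eqref{mainEst} for interior points, and it extends to $\partial M$ by continuity. The image of $\Phi$ contains $Y$, whose complement has volume at most $Cm^3$.
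\end{proof}

\begin{proof}[Proof of Corollary \ref{GHCor}]
If either $\rho(p,q)$ or $|\Phi(p)-\Phi(q)|$ is at most $L$, then \eqref{mainEst} gives $\rho(p,q)\le CL$. Therefore
\[\big|\min\{\rho(p,q),L\}-d_L^0(\Phi(p),\Phi(q))\big|\le C\sqrt{mL}\]
for all $p,q$. The triangle inequality for $d_L^0$ now bounds $d_L(p,q)$ from above, and the choice $z=q$ bounds it from below. So $\Phi$ distorts $d_L$ by at most $C\sqrt{mL}$, and its image is $Cm$-dense.
\end{proof}

\subsection{Obtaining the Conformal Factor}

We now allow any $\delta$ in Proposition \ref{chart}, and we write $\sigma$ explicitly again. The operator and Hilbert-Schmidt norms of $d\Phi$ are $\|d\Phi\|$ and $|d\Phi|$.

\begin{lem}\label{badEnergy}
For every ball $B$ of radius $r\ge m$,
\begin{align*}
\int_{\Phi^{-1}(B)\setminus\sigma(Y)}|d\Phi|^2+|d\Phi|^3\le C_\delta\,mr^2.
\end{align*}
\end{lem}

\begin{proof}
The part of the integral over $\Omega_{\delta/4}$ is controlled by Proposition \ref{chart}. Let $f_1$ equal $(8Q/\delta-1)_+$ on $\Omega_{\delta/4}$ and $1$ elsewhere, and put $f=2f_1+(|d\Phi|^{1/2}-2)_+$. Then $f$ has compact support, and $f^2\ge\max\{1,|d\Phi|\}$ outside $\Omega_{\delta/4}$. Theorem \ref{BKKS} gives $\int|\nabla f|^2\le C_\delta m$.

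Choose an interior point $p\in\Phi^{-1}(B)$. By Theorem \ref{Green} there is a universal $K$ such that $\rho_p\le Kr$ on $\Phi^{-1}(B)$. The same theorem gives $|\Phi-\Phi(p)|\le Cr$ on $\{\rho_p\le2Kr\}$. Let $\chi=\min\{1,(2-\rho_p/(Kr))_+\}$. The Caccioppoli inequality and \eqref{Hardy} give
\begin{align*}
\int(f\chi)^2|d\Phi|^2\le4\int|\Phi-\Phi(p)|^2|\nabla(f\chi)|^2\le Cr^2\int|\nabla f|^2.
\end{align*}
This bounds the remaining part.
\end{proof}

We will first multiply lengths by about $\|d\Phi\|$, which removes shortcuts at a small cost in volume. Then we shrink whatever is still far from the chart. The set $W$ below plays the role of the good set of Allen, Perales and Sormani \cite{APS}.

\begin{prop}\label{factor}
Let $0<\epsilon<\frac1{10}$ and $\delta=\epsilon^2$. If $m\le m_0(\epsilon)$, there are a compact set $Z\supset M\setminus\sigma(Y)$ and a smooth $\lambda>0$, with $\lambda=1$ outside $Z$ and $\lambda\le1$ on $\sigma(Y)$, such that $\hat g=\lambda^2g$ and its distance $\hat d$ satisfy:
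\begin{enumerate}
\item $|\partial Z|+|\partial Y|+|\R^3\setminus\Phi(M\setminus Z)|\le\epsilon$;
\item $\Vol_{\hat g}(\Phi^{-1}(B)\setminus\sigma(Y))\le\epsilon$ for all balls $B$ of radius $1/\epsilon$;
\item $\hat d(x,x')\ge(1-\epsilon^2)|\Phi(x)-\Phi(x')|-2\epsilon$ for all $x,x'\in M$;
\item $\hat d(x,x')\le|\Phi(x)-\Phi(x')|+C\epsilon$ whenever $|\Phi(x)-\Phi(x')|\le1/\epsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
Here $o(1)$ denotes a quantity which tends to zero with $m$ for fixed $\epsilon$, uniformly over $\mathcal M$.

\emph{Step 1.} By a partition of unity choose a smooth $\bar\lambda>0$, equal to $1$ on $\sigma(Y)$, with
\[(1-\delta)\|d\Phi\|\le\bar\lambda\le2\|d\Phi\|+\eta.\]
Here $0<\eta\le1$ is so small that $\eta^2\Vol(M\setminus\sigma(Y))\le m$. Let $\bar d$ be the distance of $\bar g=\bar\lambda^2g$. Then $(1-\delta)\Phi$ is $1$-Lipschitz for $\bar d$.

Let $W$ be the set of $y\in Y$ for which $\{y'\in B_{2/\epsilon}(y):(y,y')\text{ is bad}\}$ has volume at most $m$. Its complement is bounded, and \eqref{bad} gives $|\R^3\setminus W|\le C_\epsilon m$. With Lemma \ref{badEnergy} we obtain
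\begin{align}\label{small}
\int_{\Phi^{-1}(B)\setminus\sigma(W)}\bar\lambda^2+\bar\lambda^3=o(1)\quad\text{for all balls $B$ of radius }1/\epsilon.
\end{align}
If $y,y'\in W$ and $|y-y'|\le2/\epsilon-\epsilon$, then some point of $B_\epsilon(y)$ forms a good pair with both. Following the two segments gives
\begin{align}\label{upper}
\bar d(\sigma(y),\sigma(y'))\le(1+\delta)(|y-y'|+2\epsilon)\le|y-y'|+C\epsilon.
\end{align}

\emph{Step 2.} Let $\psi=\bar d(\cdot,\sigma(W))$, which has compact support. We claim that for small $m$,
\begin{align}\label{components}
\diam\Phi(V)\le\epsilon\quad\text{for each component $V$ of }\{\psi>\epsilon\}.
\end{align}
Otherwise $V$ contains a path $\Gamma$ from a point $p$ to a point $q$, with $|\Phi-\Phi(p)|\le\epsilon$ on $\Gamma$ and equality at $q$. Let
\[f=\min\{1,\psi/\epsilon\}\,(2-|\Phi-\Phi(p)|)_+.\]
Then $f\ge1$ on $\Gamma$, $f=0$ on $\sigma(W)$, and $|\nabla f|\le C\bar\lambda/\epsilon$. By \eqref{small}, $\int|\nabla f|^2+|\nabla f|^3=o(1)$. Theorems \ref{Loewner} and \ref{Green} give $|\Phi(p)-\Phi(q)|=o(1)$, a contradiction.

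\emph{Step 3.} Choose $0<\theta_0<1$ with $\theta_0\max\psi\le\epsilon$. Let $\theta:M\to[\theta_0,1]$ be smooth, equal to $1$ on $\{\psi\le2\epsilon\}$ and to $\theta_0$ on $\{\psi\ge3\epsilon\}$. Define $\lambda=\theta\bar\lambda$. By the coarea formula there is $t\in(\epsilon,2\epsilon)$ with
\[|\{\psi=t\}\cap\sigma(Y)|\le C|Y\setminus W|/\epsilon=o(1).\]
Let $Z=(M\setminus\sigma(Y))\cup\{\psi\ge t\}$. Then (1) holds because $Z$ is disjoint from $\sigma(W)$, and (2) follows from \eqref{small}.

For (3), take a path from $x$ to $x'$. Consider the maximal subarcs on which $\psi>\epsilon$, and among them the finitely many on which $\psi$ exceeds $2\epsilon$. By \eqref{components}, $\Phi$ changes by at most $\epsilon$ along each of these. Each one which contains neither endpoint of the path crosses $\{\epsilon<\psi<2\epsilon\}$, and so has $\hat g$-length at least $\epsilon$. On the rest of the path $\hat g=\bar g$. Adding the pieces proves (3).

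For (4), follow a $\bar g$-shortest path from $x$ to the closure of $\sigma(W)$. Its $\hat g$-length is at most $\theta_0\max\psi+3\epsilon\le4\epsilon$. By (3), $\Phi$ changes by at most $7\epsilon$ along it. Do the same for $x'$, and apply \eqref{upper} together with $\hat d\le\bar d$.
\end{proof}

\subsection{Proof of Convergence}

\begin{proof}[Proof of Theorem \ref{Conformal}]
Apply Proposition \ref{factor} to $M_j$, with $\epsilon_j\to0$ so slowly that $m_j\le m_0(\epsilon_j)$ for large $j$. Given $p_j$, translate the target so that $\Phi_j(p_j)=0$. By (3) and (4), $\Phi_j$ distorts distances by at most $C\epsilon_j$ on any fixed ball about $p_j$, for large $j$. Its image is $Cm_j$-dense. This proves pointed GH convergence.

For almost every $r$ all the balls $U_j=B_{\hat g_j}(p_j,r)$ have finite perimeter. For large $j$,
\[\Phi_j^{-1}\big(\overline B_{r-C\epsilon_j}(0)\big)\subset U_j\subset\Phi_j^{-1}\big(B_{r+C\epsilon_j}(0)\big).\]
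Let $O_j=Y_j\cap B_{r-C\epsilon_j}(0)$. By (1), (2) and the bound $Q\le\epsilon_j^2$ on $\sigma_j(Y_j)$,
\[|B_r(0)\setminus O_j|\to0,\quad\Vol_{\hat g_j}(U_j\setminus\sigma_j(O_j))\to0,\quad\Vol_{\hat g_j}(\sigma_j(O_j))\to\tfrac43\pi r^3.\]
So the volumes converge. Since $|\partial O_j|\le4\pi r^2+\epsilon_j$, Lemma \ref{flat} gives SWIF convergence.
\end{proof}

\section{Examples and Questions for Further Study}\label{secEx}

\begin{ex}\label{exSharp}
We show that the rate $\sqrt m$ is optimal. Let $h\ne0$ be a smooth, trace free, divergence free symmetric tensor on $\R^3$, compactly supported in the unit ball $B$. The linearized Cotton-York tensor supplies such tensors. The metric $\delta_{ij}+\epsilon h_{ij}$ has scalar curvature $O(\epsilon^2)$, so a conformal factor $1+O(\epsilon^2)$ makes it scalar flat. The result lies in $\mathcal M$ and has $m=O(\epsilon^2)$. For $p,q\notin\overline B$,
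\begin{align*}
\rho(p,q)&=|p-q|+\epsilon\dot\rho(p,q)+O(\epsilon^2),\\
\dot\rho(p,q)&=-4\pi|p-q|^2I(p,q),\qquad I(p,q)=\int h(\nabla G^0_p,\nabla G^0_q),
\end{align*}
where $G^0$ is the Euclidean Green's function.

Suppose that $\dot\rho$ were additive along every line which misses $\overline B$. Since $\dot\rho=O(|p-q|^2)$, subdivision would give $I=0$ on these lines. By analyticity $I=0$ for all $p,q\notin\overline B$. An entire harmonic function agrees on $B$ with a superposition of such $G_p^0$, so $\int h(\nabla u_+,\nabla u_-)=0$ for all entire harmonic $u_\pm$. Following Calder\'on \cite{Ca}, take $u_\pm=e^{(-i\xi\pm\zeta)\cdot y}$ with $\zeta\perp\xi$ and $|\zeta|=|\xi|$. The Fourier transform satisfies $\hat h(2\xi)\xi=0$, so we obtain $\hat h(2\xi)(\zeta,\zeta)=0$. Hence $h=0$, a contradiction.

So there are collinear points $p,q,z$ and a constant $a>0$ such that, for small $\epsilon$ of a suitable sign,
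\[\rho(p,z)-\rho(p,q)-\rho(q,z)\ge a\sqrt m.\]
No map into any metric space can reproduce $\rho$ on these points with error $o(\sqrt m)$.
\end{ex}

\begin{ex}\label{exMisner}
Theorem \ref{Green} fails when there is a handle. Misner's wormhole \cite{Mi} is a scalar flat, conformally flat metric on $\R^3\setminus(B_a(e)\cup B_a(-e))$, where $|e|=1$ and the two spheres are identified by the reflection which exchanges $\pm e$. As $a\to0$, the mass tends to zero and the metric becomes Euclidean away from $\pm e$.

By the Harnack inequality and B\^ocher's theorem, Green's functions subconverge to nonnegative combinations of Euclidean Green's functions, with total flux one. For a fixed pole $y\ne\pm e$ this gives $\rho(y,y')\to|y-y'|$. A point $p$ on the throat is fixed by the reflection, so
\[\frac1{\rho(p,y)}\to\frac1{2|y-e|}+\frac1{2|y+e|}.\]
For $y_\pm=\pm\frac{11}{10}e$ and small $a$ we find $\rho(p,y_\pm)\le\frac15$ and $\rho(y_+,y_-)\ge2$. This is incompatible with \eqref{mainEst}.
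\end{ex}

\begin{ex}
Let $\partial M=\emptyset$. Let $u$ be the weak IMCF \cite{HI} which starts from a smooth, connected, outward minimizing surface of nonnegative Hawking mass. Its leaves are connected, $|\Sigma_t|=e^t|\Sigma_0|$, and for almost every $t$ they satisfy $H=|\nabla u|$ and $\int_{\Sigma_t}H^2\le16\pi$. So $f=\min\{1,(t+1-u)_+\}$ has $\int|\nabla f|^3\le16\pi$ and $\int|\nabla f|^2\le C|\Sigma_t|^{1/2}$. Theorems \ref{Loewner} and \ref{Green} give
\[\diam\Phi(\Sigma_t)\le C\big(m+|\Sigma_t|^{1/2}\big).\]
In \cite{A} a bound on the intrinsic diameter of the leaves is a hypothesis. In harmonic coordinates a diameter bound is automatic, with no regularity assumption on the flow.

Theorem \ref{Green} shows that $\Phi$ maps the level set $\{\rho_p=r\}$ to within $C(m+\sqrt{mr})$ of a round sphere. We do not know whether the same holds for the leaves of IMCF. We also do not know whether the factors $\lambda_j$ in Theorem \ref{Conformal} can be chosen canonically.
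\end{ex}

\end{document}
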